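# Simple Gelfand–Tsetlin modules for the orthogonal Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple Gelfand–Tsetlin modules of $\mathfrak{so}_n$, with arbitrary singular weights, by their lowest $\mathfrak{so}_{n-1}$-types. We then count them by computing the coherent continuation representation. We also prove that $U(\mathfrak{so}_n)$ is free over its Gelfand–Tsetlin subalgebra, and that the conjectured Galois order structure does not exist for $n\ge4$.

## 1. Introduction

Let $\mathfrak g_k=\mathfrak{so}_k(\mathbb C)$, with rank $r_k=\lfloor k/2\rfloor$ and Weyl group $W_k$. All weights are $\rho$-shifted. The Gelfand–Tsetlin subalgebra $\Gamma\subset U=U(\mathfrak g_n)$ is generated by the centres $Z(\mathfrak g_k)$ of the chain $\mathfrak g_2\subset\dots\subset\mathfrak g_n$. Its characters, called *weights*, are arrays $\lambda=(\lambda^2,\dots,\lambda^n)$ with rows $\lambda^k\in\mathbb C^{r_k}$ taken modulo $W_k$. A *GT module* is a $U$-module $M$ on which $\Gamma$ acts locally finitely. Its generalized weight spaces are denoted $M_\lambda$.

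**Previous results.** For $\mathfrak{gl}_n$, Ovsienko [O] proved freeness over $\Gamma$, and the theory of Galois orders [FO] bounds the number of simple modules with a given weight. The simple GT modules were classified by Kamnitzer, Tingley, Webster, Weekes and Yacobi [KTWWY]; see also [W, SW].

For general $\mathfrak{so}_n$, the known theory concerns generic weights. Mazorchuk [Ma] constructed generic modules. Disch [D] gave rational formulas for them, embedded $U$ in a skew group algebra, and showed that $\Gamma$ is a Harish-Chandra subalgebra. He conjectured that generic modules have finite length and that $U$ is a Galois order. Colarusso and Evens proved that the classical Gelfand–Zeitlin map is surjective [CE2] and that the map given by its top two rows is flat [CE1]. The recent diagrammatic theory of weight modules for iYangians [SSX] excludes involutions with fixed vertices, which is the case relevant here. To my knowledge, Theorems A–C below are new.

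### Classification

Fix $n\ge3$. Put $\mathfrak g=\mathfrak g_n$, $\mathfrak k=\mathfrak g_{n-1}$, $K=SO_{n-1}$, $r=r_n$ and $s=r_{n-1}$. We write $y\in\mathbb C^r$ and $x\in\mathbb C^s$ for infinitesimal characters of $\mathfrak g$ and $\mathfrak k$. Order $\mathbb C$ by real part and then by imaginary part, and put $t^+=\max(t,-t)$.

Let $C\in Z(\mathfrak k)$ be the Casimir element with eigenvalue $(x,x)=\sum x_i^2$. The $Z(\mathfrak k)$-characters of a simple GT module $L$ lie in one coset of $\mathbb Z^s$, so $C$ has a least eigenvalue on $L$. Let $L^{\rm low}$ be its generalized eigenspace. The simple $\mathfrak k$-submodules of $L^{\rm low}$ are the *lowest types* of $L$.

Call $x$ *admissible* for $y$ if, as multisets,
$$\{x_i^+-\tfrac12 : x_i^+>\tfrac12\}\subset\{y_1^+,\dots,y_r^+\}.$$

Let $m$ be the number of coordinates of $x$ equal to $\pm\frac12$. In the *normal form* of $x$ these come last, the other $x_i^+$ weakly decrease, and all coordinates are $\ge0$ except, if unavoidable, $x_s$. This representative is dominant. Let $\mathfrak l\subset\mathfrak k$ be the subalgebra $\mathfrak{so}_{2m}$ or $\mathfrak{so}_{2m+1}$ on the last $m$ coordinates.

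A simple $\mathfrak k$-module $N$ with infinitesimal character $x$ is the translate of a unique simple module $N^{\rm reg}$ at a chosen regular dominant point of $x+\mathbb Z^s$. Call $N$ *full* if the $\tau$-invariant of $N^{\rm reg}$ contains no simple root of $\mathfrak l$. This is automatic if $m=0$. If $n$ is odd and $m\ge1$, let $N^\sharp$ be the translate of $N^{\rm reg}$ to $(x_1,\dots,x_{s-1},-x_s)$.

For even $k<n$, let $\sigma_k$ be conjugation by $\operatorname{diag}(-1_k,1_{n-k})$. These automorphisms fix $\Gamma$ pointwise and generate a finite group $\Sigma$.

**Theorem A.** *Suppose no coordinate of $y$ is zero. The lowest types of simple GT modules with infinitesimal character $y$ are exactly the full simple GT $\mathfrak k$-modules $N$ with admissible infinitesimal character. For each such $N$:*

1. *If $n$ is even or $m=0$, exactly one of these modules has lowest type $N$, and it has no other lowest type.*
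2. *If $n$ is odd and $m\ge1$, then $N^{\sharp\sharp}\cong N$, and a module with lowest type $N$ has exactly the lowest types $N,N^\sharp$. There is one such module if $N^\sharp\not\cong N$. Otherwise there are two, interchanged by $\sigma_{n-1}$.*

At any other infinitesimal character, the simple modules are the nonzero translates of those at a regular one. So Theorem A classifies all simple GT modules by induction on $n$. Section 6.4 reduces the recursion, up to $\Sigma$, to finite linear algebra.

### Enumeration

Let $\Lambda=\prod_{k=2}^n\Lambda_k$, where $\Lambda_k$ is a coset of $\mathbb Z^{r_k}$. A module is *of class $\Lambda$* if its weights have representatives in $\Lambda$. Every simple GT module is of some class. Let $W_k^\Lambda\subset W_k$ be the stabilizer of $\Lambda_k$, and put $W^\Lambda=\prod_{k<n}W_k^\Lambda$.

An *edge* is a linear form $\lambda^k_i\pm\lambda^{k+1}_j$, taken up to sign, whose values on $\Lambda$ lie in $\frac12+\mathbb Z$. A *path system* is a set $\pi$ of edges in which each coordinate has at most one edge going up and at most one going down. Let $\mathcal F_n$ be the $\mathbb Q$-span of the functions $\prod_{e\in\pi}\operatorname{sgn}e$ on $\Lambda$.

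**Theorem B.** *For any $y\in\Lambda_n$, with stabilizer $W_y\subset W_n$, the number of $\Sigma$-orbits of simple GT modules of class $\Lambda$ with infinitesimal character $y$ is*
$$\dim\mathcal F_n^{\,W^\Lambda\times W_y}.$$
*The group $\Sigma$ acts trivially unless some even row $k<n$ contains both an integer and an element of $\frac12+\mathbb Z$.*

*For the class and infinitesimal character of a finite-dimensional simple module, the number of simple GT modules is the coefficient of $\prod_{k=2}^{n-1}t_k^{r_k}$ in*
$$\Big(1+\sum_{i=2}^{n-1}t_i\cdots t_{n-1}\Big)^{r_n}\ \sum_{\eta}\ \prod_{\substack{2\le i\le j<n\\ \eta_i\cdots\eta_j=(-1)^{j-i}}}\frac1{1-t_i\cdots t_j}.\tag{1}$$
*Here $\eta=(\eta_2,\dots,\eta_{n-1})$ runs over sign vectors with $\eta_k=1$ for odd $k$.*

For $n=3,4,5,6,7$, formula (1) gives $3,\ 8,\ 35,\ 184,\ 1139$.

**Theorem C.** *The orthogonal Gelfand–Zeitlin map is flat, and $U$ is a free left and right $\Gamma$-module. Finitely generated GT modules have finite length and finite-dimensional weight spaces. For every weight $\lambda$,*
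$$1\le\sum_{L\ \mathrm{simple}}\dim L_\lambda\le\prod_{k<n}|W_k|.$$

Disch's generic $U$-modules have finite-dimensional weight spaces, so Theorem B proves his finite length conjecture for them. Section 7 shows that the expected Galois order structure does not exist. We do not compute the characters of individual simple modules, and we do not treat the quantum algebra.

## 2. Standard facts

A weight $\mu$ is *dominant* if $\langle\mu,\alpha^\vee\rangle\notin\mathbb Z_{<0}$ for all positive roots $\alpha$. Write $\Delta(\mu),L(\mu),P(\mu)$ for the Verma, simple and projective objects of category $\mathcal O$. Let $U_x$ be the central quotient of $U(\mathfrak k)$ at $x$. The letter $F$ denotes a finite-dimensional module, with weight spaces $F^\epsilon$. We use the following facts.

**(F1)** We have $\mathcal Z:=U(\mathfrak g)^K=Z(\mathfrak g)\otimes Z(\mathfrak k)$ [Kn]. By Hilbert's theorem, each $K$-isotypic component of $U(\mathfrak g)$ is finitely generated over $\mathcal Z$.

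The finite-dimensional simple module $V_x$ occurs in $V_y$, and then once, exactly when all $y_j-x_i\in\frac12+\mathbb Z$ and the sorted absolute values satisfy $|y_1|>|x_1|>|y_2|>\cdots$.

Identities in $\operatorname{End}F\otimes U(\mathfrak k)$ can be checked on the modules $F\otimes V_x$ (Harish-Chandra). Tensoring with $F$ shifts generalized infinitesimal characters by weights of $F$ (Kostant), so it preserves GT modules.

**(F2)** [BG] Let $x$ be dominant. The summands $\theta$ of the bimodules $F\otimes U_x$ are the projective Harish-Chandra $(U(\mathfrak k),U_x)$-bimodules. Write $\theta N=\theta\otimes_{U_x}N$. The functor $\theta\mapsto\theta\Delta(x)$ is fully faithful on them. It sends indecomposables to modules $P(\mu)$ with $\mu$ minimal in $W_x\mu$. The top of such an indecomposable is simple and is killed on the left by $\operatorname{Ann}L(\mu)$. A projective functor is determined by the class of its value on the dominant Verma module.

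**(F3)** ([BG]; [J, Ch. 4]; [V, Ch. 7].) Consider a category of finite length $\mathfrak g_k$-modules closed under subquotients and tensoring with representations $F$ of $SO_k$. A *coherent family* on $\Lambda_k$ assigns to each $\mu$ a virtual module $\Phi(\mu)$ with infinitesimal character $\mu$, such that
$$F\otimes\Phi(\mu)=\sum_\epsilon\dim F^\epsilon\,\Phi(\mu+\epsilon).$$
We use rational coefficients. The group $W_k^\Lambda$ acts on coherent families, and evaluation at a regular point is bijective.

There is a basis of *simple families*. Their nonzero values at a dominant $\mu$ list the simple modules at $\mu$, once each. These values are related by translation functors. The value at $\mu$ is zero exactly when the $\tau$-invariant contains a root orthogonal to $\mu$. For a set $I$ of simple integral roots, the simple families whose $\tau$-invariant meets $I$ span the kernel of the map to $W_I$-coinvariants.

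The next lemma is due to Soergel for integral weights; see [BeG]. We include a proof of the version we need.

**Lemma 2.1.** *Let $\nu,\mu$ be dominant with integral difference and $W_\nu\subset W_\mu$. Let $T$ be translation from $\nu$ to $\mu$, with adjoint $T^*$. Identify the completed centres with $R^{W_\nu}\supset R^{W_\mu}$, where $R$ is the ring of power series in the displacement from $\nu$ or $\mu$. Then $T$ and $T^*$ are $R^{W_\mu}$-linear, and $TT^*\cong R^{W_\nu}\otimes_{R^{W_\mu}}(-)$ compatibly with the action of $R^{W_\nu}$.*

*Proof.* By (F1), the two actions of the centre on $F\otimes M$ satisfy every equation of the union of the graphs $\{(\xi+\epsilon,\xi)\}$, where $\epsilon$ is a weight of $F$. For the $F$ defining $T$, only the branch $\epsilon=\mu-\nu$ passes through $(\mu,\nu)$. This gives linearity for $T$, and the transposed statement gives it for $T^*$.

By (F2), $TT^*$ is a sum of $|W_\mu/W_\nu|$ identity functors. So $\operatorname{Hom}(\mathrm{Id},TT^*)$ is free of that rank over $R^{W_\mu}$. It is therefore a maximal Cohen–Macaulay module of rank one over the regular local ring $R^{W_\nu}$, hence free. ∎

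## 3. A Capelli identity and a straightening lemma

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Identify $\mathfrak p$ with $V=\mathbb C^{n-1}$ by sending the orthonormal basis vector $v_b$ to $p_b=E_{bn}-E_{nb}$. For a $\mathfrak g$-module $M$, let $a:V\otimes M\to M$ be the action. Put $\omega=\sum v_b\otimes v_b$.

For a $\mathfrak k$-module $N$, define the natural endomorphism
$$X=\tfrac12(C_{V\otimes N}-1\otimes C_N)$$
of $V\otimes N$. On $V^{\otimes d}\otimes N$, number the copies of $V$ from the right. Let $X_j$ be $X$ applied to the $j$-th copy and the module to its right. The $X_j$ commute. Put
$$D(u)=\prod_{i=1}^s\big((u-\tfrac12)^2-x_i^2\big),\qquad G(u)=(u-\tfrac12)^{n-2r}\prod_{j=1}^r(u^2-y_j^2).$$
Let $\tilde D=D$ for $n$ odd and $\tilde D=uD$ for $n$ even. Decomposing $V\otimes V_x$ shows that $\tilde D(X)=0$.

For any $\mathfrak k$-submodule $N\subset M$ we also have
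$$aD(X)(V\otimes N)\subset\mathcal ZN.\tag{2}$$
Only even $n$ needs proof. The symmetrized Pfaffians $\mathrm{Pf}_b$ of size $n-2$ span a copy of $V$ in $U(\mathfrak k)$. They give natural maps $\beta:N\to V\otimes N$ and $\beta':V\otimes N\to N$. The central element $\beta'\beta=\sum\mathrm{Pf}_b^2$ has degree $2s$. It vanishes when $x_s=\frac12$, since then $V_x\not\subset V\otimes V_x$. By Weyl invariance it is a nonzero multiple of $D(0)$. Checking on $V\otimes V_x$ now shows that $D(X)$ is proportional to $\beta\beta'$. Since $a\beta\in\mathcal Z$, (2) follows.

For a polynomial $f$, define $z_f\in\mathcal Z$ by
$$z_fv=a(1\otimes a)f(X_1)(\omega\otimes v),$$
and put $z(u)=\sum_{i\ge0}z_{X^i}u^{-i-1}$. The following is a form of the orthogonal Capelli identity; compare [Mo].

**Lemma 3.1.** *$H(u)=\tilde D(u)z(u)$ is a polynomial, and $H\equiv G\pmod D$.*

*Proof.* We have $H(u)=z_h$ with $h(X)=(\tilde D(u)-\tilde D(X))/(u-X)$. This is a polynomial of total degree at most $n$ in $u,x,y$. Let $\mathsf F_k$ be the generic skew-symmetric $k\times k$ matrix. By the Schur complement formula, the leading form of $H$ is
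$$\det(u-\mathsf F_n)-u\det(u-\mathsf F_{n-1}).$$

At $u=x_1+\frac12$, the operator $h(X)$ maps $V\otimes V_x$ into $V_{x+e_1}$. The branching rule therefore shows that $H(x_1+\frac12)$ vanishes on the hyperplane $y_1=x_1+\frac12$. By $W_n$-invariance it is divisible by $\prod_j((x_1+\frac12)^2-y_j^2)$. Comparing leading forms, the quotient is $1$ for $n$ even, and $x_1+c$ with $c$ constant for $n$ odd.

Conjugation by $O_{n-1}\subset SO_n$ shows that $H$ is invariant under all signed permutations of $x$. So we know its value at every root of $D$. This proves the even case. In the odd case it gives $H\equiv(u-\frac12+c)\prod_j(u^2-y_j^2)$. On the trivial representation $H=0$, while $D$ has a double root and $\prod_j(u^2-y_j^2)$ a simple root at $\frac12$. Hence $c=0$. ∎

**Corollary 3.2.** *Let $M$ be a $\mathfrak g$-module with infinitesimal character $y$, and $N\ne0$ a $\mathfrak k$-module with infinitesimal character $x$. Then $D$ divides $fG$ in each of these cases:*

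1. *$N\subset M$ and $af(X)(V\otimes N)=0$;*
2. *$N$ is a $\mathfrak k$-quotient of $M$ and $f(X)=0$ on $V\otimes N$.*

*Proof.* It suffices to show that all $z_{fX^i}$ vanish at $(y,x)$, for then $f(u)z(u)$ is a polynomial. In case 1 this is immediate.

For case 2, put $a^*v=\sum v_b\otimes p_bv$, and let $\mathrm{ev}$ contract two copies of $V$. The operator $X_1+X_2$ kills $\omega\otimes M$, and $\mathrm{ev}\circ(X_1+X_2)=0$. By naturality, for any polynomial $g$,
$$z_g=a\,g(-X)\,a^*=\mathrm{ev}\circ g(X_1)\circ(1\otimes a^*)\,a^*.$$
If $f$ divides $g$, the composite of this map with $M\to N$ is zero. ∎

Factor $D=D_-D_+$, where $D_-$ contains the roots $<0$. Then $x$ is admissible exactly when $D_-\mid G$. Zero is a root of $D_+$ of multiplicity $m$.

Call a $\mathfrak k$-submodule $N\subset M$ with an infinitesimal character *extremal* if $a$ kills the generalized eigenspaces of $X$ in $V\otimes N$ with negative eigenvalue. This holds whenever $N$ lies in the lowest generalized eigenspace of $C$. Corollary 3.2, with $f=\tilde D/D_-$, shows that **a nonzero extremal submodule has admissible infinitesimal character**.

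Let $B^dN\subset V^{\otimes d}\otimes N$ be the common generalized kernel of $X_1,\dots,X_d$.

**Lemma 3.3.** *Suppose $M$ has an infinitesimal character and is generated by an extremal submodule $N$ with infinitesimal character $x$. Then all eigenvalues of $C$ on $M$ are $\ge(x,x)$. The generalized eigenspace $M^{\rm low}$ for $(x,x)$ is the sum of the images of $B^dN$ for $0\le d\le m$.*

*Proof.* Put $M_d=\sum_{e\le d}\mathfrak p^eN$. For $d\ge1$, the action gives an $S_d$-invariant surjection $\phi:V^{\otimes d}\otimes N\to M_d/M_{d-1}$. Consider the ideal
$$I=\{f\in\mathbb C[X_1,\dots,X_d]:\phi f=0\}.$$
Let $w_j$ interchange copies $j$ and $j+1$, and let $Q_j$ contract them and insert $\omega$. The split Casimir on these two copies is $w_j-Q_j$. This gives Nazarov's relation [N]
$$X_{j+1}w_j=w_jX_j+1-Q_j.$$

We claim that $\phi fQ_j=0$ for every $f$. The variables other than $X_j,X_{j+1}$ commute with $Q_j$, so we may assume $f$ involves only these two. Inserting $\omega$, applying $f$ and acting twice is the action of an element of $\mathcal Z$ on $M_{j-1}$. It preserves $M_{j-1}$, which proves the claim.

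Put $\delta=X_{j+1}-X_j$ and $\partial_jf=(f-f^{w_j})/\delta$. For $f\in I$, expanding $\phi fw_j=0$ gives
$$f^{w_j}+\partial_jf\in I,\qquad\text{and hence}\qquad(\delta-1)f^{w_j}\in I.\tag{3}$$
So if $c$ is a zero of $I$ and $c_{j+1}\ne c_j+1$, then $w_jc$ is also a zero. We can therefore move the least coordinate of $c$ to the first position. By (2) and extremality, $D_+(X_1)\in I$. Thus all $c_j\ge0$.

The map $\phi$ kills the joint generalized eigenspaces whose eigenvalue $c$ is not a zero of $I$. On the others, $C$ has eigenvalue $(x,x)+2\sum c_j\ge(x,x)$, with equality only for $c=0$.

Finally, localize $I$ at $0$. By (3), the localized ideal is stable under the $w_j$ and the $\partial_j$. It contains $X_1^m$. If $d>m$, it therefore contains $\partial_m\cdots\partial_1X_1^m=\pm1$. ∎

## 4. Freeness and finiteness

**Proposition 4.1.** *The symbols of the standard generators of $\Gamma$ form a regular sequence. Consequently the Gelfand–Zeitlin map is flat and $U$ is free over $\Gamma$ on both sides.*

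*Proof.* Their zero set $\mathcal N_n$ consists of the $\xi\in\mathfrak g$ whose corners $\xi_k\in\mathfrak g_k$ are all nilpotent. We show by induction that its intersection with each nilpotent orbit $O$ is isotropic. The argument adapts the one for orbital varieties [CG, §3.3]. The case $n=2$ is trivial.

Take an irreducible subvariety of $\mathcal N_n\cap O$. After replacing it by a smooth variety dominating it, we can write $\xi=g\cdot e$ and $\xi_{n-1}=k\cdot e'$. Here $g,k$ are morphisms to $SO_n,K$, and $e,e'$ are fixed elements of the nilradicals of Borel subalgebras $\mathfrak b,\mathfrak b'$. The two orbit symplectic forms pull back, up to a common sign, to the differentials of
$$\alpha=\langle\xi,dg\,g^{-1}\rangle,\qquad\alpha'=\langle\xi,dk\,k^{-1}\rangle.$$
With $h=k^{-1}g$, we have $\alpha-\alpha'=\langle h\cdot e,dh\,h^{-1}\rangle$.

The diagonal subgroup $K\subset SO_n\times K$ is spherical (see [CE1]), so a Borel subgroup of $K$ has finitely many orbits on the flag variety of $\mathfrak g$. After shrinking, $h$ lies in one double coset, and $dh\,h^{-1}$ takes values in $\mathfrak b'+h\cdot\mathfrak b$. Now $h\cdot e$ is orthogonal to $h\cdot\mathfrak b$, and its corner $e'$ is orthogonal to $\mathfrak b'$. Thus $\alpha=\alpha'$, and $d\alpha'=0$ by induction.

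It follows that
$$\dim\mathcal N_n\le\tfrac12(\dim\mathfrak g-r_n)=\dim\mathfrak g-\sum_{k=2}^n r_k.$$
So the symbols form a homogeneous regular sequence, and $S(\mathfrak g)$ is free over the algebra they generate. A homogeneous basis lifts to a basis of $U$ over $\Gamma$. ∎

**Proposition 4.2.** *Finitely generated GT modules have finite length and finite-dimensional weight spaces.*

*Proof.* Use induction on $n$. It suffices to treat $U/U\mathfrak m$ for a maximal ideal $\mathfrak m\subset\Gamma$. This module is $\mathbf U\otimes_{U_x}N$, where $\mathbf U=U\otimes_{\mathcal Z}\mathbb C_{y,x}$ and $N$ is the analogous $\mathfrak k$-module.

By (F1), $\mathbf U$ has finite $K$-multiplicities. There are only finitely many simple Harish-Chandra bimodules with given left and right infinitesimal characters. Hence each generalized left $Z(\mathfrak k)$-eigenspace of $\mathbf U$ has finite length, and is a quotient of some $F\otimes U_x$. By induction, each generalized $Z(\mathfrak k)$-eigenspace of $U/U\mathfrak m$ has finite length and finite-dimensional weight spaces.

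Every nonzero subquotient of $U/U\mathfrak m$ contains a nonzero extremal submodule. So it has a nonzero eigenspace at one of the finitely many admissible points of $x+\mathbb Z^s$. This bounds the length. ∎

## 5. Proof of Theorem A

The strategy is modelled on Vogan's lowest $K$-types [V]. Assume $y$ has no zero coordinate, so $G(0)\ne0$. Let $x$ be admissible and in normal form. Conjugating by $\operatorname{diag}(1,\dots,1,-1,-1)$ if necessary, we may assume $x_s\ge0$.

Let $\mathbf M$ be the quotient of $\mathbf U$ by the $\mathfrak g$-submodule generated by $a(\tilde D/D_-)(X)(V\otimes U_x)$. It is a $(U,U_x)$-bimodule. The module $M(N)=\mathbf M\otimes_{U_x}N$ is universal among modules with infinitesimal character $y$ that receive a map from $N$ with extremal image. Put $A=\mathbf M^{\rm low}$, so that $M(N)^{\rm low}=A\otimes_{U_x}N$.

For $0\le d\le m$, obtain $\mu_d$ from $x$ by negating the first $d$ coordinates equal to $\frac12$. Let $\theta_d$ be the projective bimodule with $\theta_d\Delta(x)=P(\mu_d)$, and let $Y_d$ be its top. Put $x_\pm=(x_1,\dots,x_{s-1},\pm x_s)$. Define $\Theta$ as follows.

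- If $n$ is even or $m=0$, put $\Theta=\theta_+=\theta_m$, and ignore the sign $-$ below.
- Otherwise put $\Theta=\theta_m\oplus\theta_{m-1}$. Call the summand with even index $\theta_+$ and the other $\theta_-$.

These $\mu_d$ are antidominant for $\mathfrak l$. By BGG reciprocity, computed in $\mathfrak l$, the module $\theta_\pm\Delta(x)$ has one Verma factor for each point of $W_{\mathfrak l}x_\pm$. Thus $\Theta\Delta(x)$ has the factors $\Delta(x-\epsilon)$, once each, where $\epsilon$ runs over the $2^m$ vectors with entries $0,1$ supported on the last $m$ coordinates. By (F2), the multiplicity of a simple $K$-module $F$ in $\Theta$ is
$$[\Theta:F]=\dim\operatorname{Hom}(F\otimes\Delta(x),\Theta\Delta(x))=\sum_\epsilon\dim F^{-\epsilon}.\tag{4}$$

**Proposition 5.1.** *$A\cong\Theta$.*

*Proof. Step 1: $A$ is a quotient of $\Theta$.* By Lemma 3.3, $A$ is a quotient of $\bigoplus_{d\le m}B^dU_x$. All Verma factors of $B^d\Delta(x)$ have the form $\Delta(x-\epsilon)$. So every simple quotient of $A$ is some $Y_d$.

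Suppose $Y_d$ is a quotient with $d<m$ ($n$ even) or $d<m-1$ ($n$ odd). Let $\alpha$ be the simple root $e_s$ or $e_{s-1}+e_s$, respectively. Then $\langle\mu_d,\alpha^\vee\rangle=1$. So $L(\mu_d)$ is a quotient of a module $\Delta'$ induced from a one-dimensional module of the parabolic subalgebra attached to $\alpha$.

The module $V\otimes\Delta'$ has a filtration by highest weight modules, indexed by the highest weights of $V$ for the Levi factor. The operator $X$ is scalar on each layer. The layers involving the coordinates of $\alpha$ are indexed by $e_s$, respectively $e_{s-1}$ and $e_s$, and there $X=1$. So $X=0$ on at most $m-1$ layers.

Hence $f(X)$ kills $V\otimes L(\mu_d)$ for some $f$ with $u^m\nmid f$. Its matrix entries lie in $\operatorname{Ann}L(\mu_d)$, so it also kills $V\otimes Y_d$. Since $Y_d$ is a $\mathfrak k$-quotient of $\mathbf M$ and $G(0)\ne0$, this contradicts Corollary 3.2.

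By Lemma 3.3, $A$ is also a quotient of $\bigoplus_{e\le m}S^eV\otimes U_x$. For each remaining $d$, the weight $\mu_d-x$ occurs exactly once in $\bigoplus_{e\le m}S^eV$. So $Y_d$ occurs at most once in the top of $A$. This proves Step 1.

*Step 2: $[A:F]\ge[\Theta:F]$ for all $F$.* Let $J=\{i:x_i>\frac12\}$. Renumber the $y_j$ so that $x_i-\frac12=\pm y_i$ for $i\in J$. These equations, with their signs fixed, define an affine subspace $\mathfrak S$ through $(y,x)$. Write $(\hat y,\hat x)$ for its variable point. Over $\mathbb C[\mathfrak S]$, put
$$f(u)=\tilde D(u)\Big/\prod_{i\in J}(u-\tfrac12+\hat x_i),\qquad q(u)=\prod_\epsilon\big(u-(\hat x-\epsilon,\hat x-\epsilon)\big).$$
Divide $U\otimes_{\mathcal Z}\mathbb C[\mathfrak S]$ by the $U\otimes\mathbb C[\mathfrak S]$-submodule generated by $af(X)(V\otimes1)$. Then divide by the image of left multiplication by $q(C)$, and call the result $\mathbf Q$.

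Each $\operatorname{Hom}_K(F,\mathbf Q)$ is a finitely generated $\mathbb C[\mathfrak S]$-module. The fibre of $\mathbf Q$ at $(y,x)$ is a quotient of $A$.

Consider the regular integral points of $\mathfrak S$ with half-odd differences $\hat y_j-\hat x_i$, all $\hat x_i<0$, and $|\hat y_1|>|\hat x_1|>|\hat y_2|>\cdots$. For $i\in J$ the gap $|\hat y_i|-|\hat x_i|$ equals $\frac12$. Require all other gaps, and all absolute values, to be large relative to $F$. These points are Zariski dense in $\mathfrak S$.

At such a point, $V_{\hat y}$ contains every $V_{\hat x-\epsilon}$ and no $V_{\hat x-e_i}$ with $i\in J$. By Burnside's theorem, the fibre of $\mathbf Q$ surjects onto $\bigoplus_\epsilon\operatorname{Hom}(V_{\hat x},V_{\hat x-\epsilon})$. In this space $F$ has multiplicity $\sum_\epsilon\dim F^{-\epsilon}$. Upper semicontinuity of fibre dimension and (4) prove Step 2. So the surjection of Step 1 is bijective. ∎

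**Lemma 5.2.** *Let $N$ be a simple GT $\mathfrak k$-module with infinitesimal character $x$. Then $M(N)\ne0$ if and only if $N$ is full. In that case $\theta_+N$ has simple socle $N$, and $\theta_-N$ has simple socle $N^\sharp$. Every full composition factor of $\theta_\pm N$ is isomorphic to its socle.*

*Proof.* If $m=0$, then $\Theta=U_x$ and there is nothing to prove. Let $m\ge1$. Obtain $\nu_\pm$ from $x_\pm$ by adding the same large, widely spaced, decreasing integers to the first $s-m$ coordinates. Put $\mu=\nu_+-(\frac12,\dots,\frac12)$. These weights are dominant, and $W_\mu=W_{\mathfrak l}$.

Let $T_\pm$ be translation from $\nu_\pm$ to $x_\pm$, and $T'_\pm$ translation from $\nu_\pm$ to $\mu$. Comparing Verma factors gives
$$\theta_\pm T_+\cong T_\pm T_\pm'^*T'_+.$$
Write $N=T_+\tilde N$ with $\tilde N$ simple, and put $E=T'_+\tilde N$. By (F3), $E$ is simple if $N$ is full, and zero otherwise. If $E=0$, then $\Theta N=0$ and so $M(N)=0$. If $E\ne0$, then $\tilde N$ embeds in $T_+'^*E$, so $N$ embeds in $\theta_+N$. This proves the first assertion. By conjugation it also holds at $x_-$.

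By Lemma 2.1, $T'_\pm T_\pm'^*E=\mathsf C\otimes E$, where $\mathsf C$ is a local Artinian complete intersection. Hence the only possible full composition factor of $\theta_\pm N$ is the translate of $N^{\rm reg}$ to $x_\pm$.

Let $Y\subset T_\pm'^*E$ be the submodule killed by the maximal ideal of the centre. The socle of $\mathsf C$ is one-dimensional, so $T'_\pm Y$ has length at most one. Thus $T_\pm Y$ has at most one full composition factor, counted with multiplicity.

Let $N'\subset\theta_\pm N$ be simple. It is extremal in $M(N)$, so $M(N')\ne0$ and $N'$ is full. The inclusion is adjoint to a map $T_\pm^*N'\to T_\pm'^*E$. The completed centre at $\nu_\pm$ is generated by power series in the first $s-m$ coordinates and invariant power series in the last $m$. By Lemma 2.1, the former act by scalars on the target and the latter by scalars on the source. So the image lies in $Y$, and $N'\subset T_\pm Y$. The socle of $\theta_\pm N$ is therefore simple or zero.

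It remains to show that $\theta_-N\ne0$ when $n$ is odd. The automorphism $\sigma_{n-1}$ gives $M(N)$ a $\mathbb Z/2$-grading in which $\mathfrak p$ is odd. It acts on $\mathbf M$ as $-1\in K$, so $\theta_+N$ is even and $\theta_-N$ is odd. Since $D(0)=0\ne G(0)$, Corollary 3.2 shows that
$$a(B^1N')\ne0\quad\text{for every nonzero extremal }N'\text{ with infinitesimal character }x_\pm.\tag{5}$$
For $N'=N$, this image lies in $\theta_-N$. ∎

*Proof of Theorem A.* A simple GT module has a lowest type $N$, by Proposition 4.2. This $N$ is extremal, so its infinitesimal character is admissible. The simple modules with lowest type $N$ are exactly the simple quotients of $M(N)$, which is a finitely generated GT module. By Lemma 5.2 they exist exactly when $N$ is full.

Let $\bar M$ be the quotient of $M(N)$ by the largest submodule meeting $M(N)^{\rm low}$ trivially. Every simple quotient factors through $\bar M$, and $\bar M^{\rm low}=\Theta N$.

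In case 1, every nonzero submodule of $\bar M$ contains the socle $N$ of $\Theta N$. So $\bar M$ is simple.

In case 2, $N^\sharp$ is the socle of the odd part of $M(N)^{\rm low}$. This description does not depend on the choice between $x_+$ and $x_-$, so applying it at $x_-$ gives $N^{\sharp\sharp}\cong N$.

A nonzero graded submodule of $\bar M$ contains $N$ or $N^\sharp$. If it contains $N^\sharp$, then by (5) it meets $\theta_+N$ and so contains $N$. Thus $\bar M$ is graded simple. Intersecting a maximal submodule with its image under the grading involution shows that $\bar M$ is either simple or of the form $L\oplus L^{\sigma_{n-1}}$ with $L$ simple. By the universal property,
$$\operatorname{End}_{\mathfrak g}\bar M=\operatorname{Hom}_{\mathfrak k}(N,\Theta N).$$
This has dimension $1$ if $N^\sharp\not\cong N$, and then $\bar M$ is simple. Otherwise it has dimension $2$, and $\bar M$ is a sum of two non-isomorphic simple modules. ∎

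## 6. Coherent continuation and counting

Let $\mathcal C_n$ be the $\Sigma$-coinvariants of the space of coherent families of finite length GT modules of class $\Lambda$. It has a basis indexed by $\Sigma$-orbits of simple families. For $\lambda\in\Lambda$, define
$$\operatorname{ch}\Phi(\lambda)=|\operatorname{Stab}_{W^\Lambda}\lambda|\cdot\dim\Phi(\lambda^n)_\lambda.$$

**Theorem 6.1.** *The map $\operatorname{ch}$ is a $W_n^\Lambda$-equivariant isomorphism $\mathcal C_n\to\mathcal F_n^{W^\Lambda}$.*

Equivariance is clear, and for $n=2$ both sides are $\mathbb Q$. Assume the theorem for $n-1$. We show that the dimensions agree, and then that the image of $\operatorname{ch}$ contains $\mathcal F_n^{W^\Lambda}$.

### 6.1. Dimensions

For a path system $\pi$, choose an integer array $\xi_\pi$ on which all edges of $\pi$ vanish. Choose it with nonzero entries whose absolute values differ on different paths, counting isolated coordinates as paths. No other edge then vanishes on $\xi_\pi$.

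The functions $\prod_{e\in\pi}\operatorname{sgn}e$ are linearly independent. Indeed, take a maximal $\pi$ occurring in a relation. Far out in the direction $\xi_\pi$, we can vary the signs of the edges of $\pi$ independently while fixing all other signs. The alternating sum isolates the coefficient of $\pi$.

Hence $\mathcal F_n=\mathcal F_{n-1}\otimes\mathcal E$, where $\mathcal E$ has a basis indexed by matchings $\gamma$ between rows $n-1$ and $n$. Choose $y\in\Lambda_n$ with the $y_j^+$ distinct and nonzero. Normalize the top edges so that at $y$ they read $\pm x_i-y_j^+$. Then $W_{n-1}^\Lambda$ permutes the basis of $\mathcal E$.

An admissible $x\in\Lambda_{n-1}$ determines a matching $\gamma$: join each $x_i$ with $x_i^+>\frac12$ to the $y_j$ with $y_j^+=x_i^+-\frac12$, by the edge with value $\frac12$. Every matching arises in this way, and it determines $x$ up to the signs of the coordinates $\pm\frac12$.

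Conjugate $\Lambda_{n-1}$ so that $x$ is in normal form. The stabilizer of $\gamma$ is then the parabolic subgroup $W_xW_{\mathfrak l}$, except when $n$ is odd, $m\ge1$ and $x$ has a zero coordinate. In that case it is extended by the element $\iota$ that negates the last zero coordinate and the last coordinate. This $\iota$ preserves the positive integral roots, so it permutes the simple families. Since $\iota x=x_-$, it acts as $\sharp$ on full modules. When $n$ is odd, $m\ge1$ and $x$ has no zero, $\sharp$ instead interchanges the two distinct characters $x_\pm$ belonging to $\gamma$.

In all cases, Theorem A and (F3) show that the orbit of $\gamma$ contributes $\dim\mathcal C_{n-1}^{\operatorname{Stab}\gamma}$ basis elements to $\mathcal C_n$. Therefore
$$\dim\mathcal C_n=\dim(\mathcal C_{n-1}\otimes\mathcal E)^{W_{n-1}^\Lambda}=\dim\mathcal F_n^{W^\Lambda}.\tag{6}$$

### 6.2. Specializing generic modules

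Fix $\pi$, put $\xi=\xi_\pi$, and work over $\mathbb C((t))$. Its algebraic closure is isomorphic to $\mathbb C$, so our results apply over that closure. The class $\Lambda+t\xi$ has trivial groups $W_k^{\Lambda+t\xi}$ and edge set $\pi$. By (6) and Theorem A, it has exactly $2^{|\pi|}$ simple modules at each infinitesimal character.

For each $y\in\Lambda_n$, there is a generic module [D, Prop. 3.1, Cor. 3.7, §5.2] with one basis vector of weight $\lambda+t\xi$ for each $\lambda\in\Lambda$ with $\lambda^n=y$. Each term in the action of a generator changes at most one coordinate, by $\pm1$. The numerators in Disch's formulas forbid the following changes:

- $\lambda^{k+1}_j+\lambda^k_i$ from $-\frac12$ to $\frac12$;
- $\lambda^{k+1}_j-\lambda^k_i$ from $-\frac12$ to $\frac12$ if $j<i$, and from $\frac12$ to $-\frac12$ if $j\ge i$.

So for each edge of $\pi$, one of its two half-spaces spans a submodule. Each of the $2^{|\pi|}$ orthants therefore supports a nonzero subquotient. These subquotients are multiplicity free and have disjoint supports. By the count above, they are absolutely simple and exhaust the simple modules.

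Let $\mathcal S_y$ be the one on which all edges of $\pi$ are positive. There are no integral roots, so the coherent family through $\mathcal S_y$ has simple values. Each value occurs in some $F\otimes\mathcal S_y$, on whose weights the edges of $\pi$ are bounded below. So this family is $y\mapsto\mathcal S_y$.

We now reduce modulo $t$. Let $\mathbf P=U\otimes_\Gamma\mathbb C[[t]]$, formed using a weight $\lambda+t\xi$ of $\mathcal S_y$. It is free over $\mathbb C[[t]]$ by Proposition 4.1. Each $\Gamma u\Gamma$ is a finitely generated right $\Gamma$-module [D, §5.2]. By Hensel's lemma, $\mathbf P$ is therefore the direct sum of components indexed by weights modulo $t$. Each component is free, and has finite rank by Proposition 4.2.

The image of $\mathbf P$ in $\mathcal S_y$ is thus a lattice whose components are free of finite rank. Let $\Phi_\pi(y)$ be the class of its reduction modulo $t$. Any two finitely generated $U\otimes\mathbb C[[t]]$-lattices are commensurable. By the usual Brauer–Nesbitt argument, the class of the reduction is independent of the lattice and additive in exact sequences. Reduction also commutes with $F\otimes-$. So $\Phi_\pi$ is a coherent family, and counting ranks gives
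$$\operatorname{ch}\Phi_\pi=\sum_{w\in W^\Lambda}w\cdot\prod_{e\in\pi}\frac{1+\operatorname{sgn}e}{2}.$$
These functions span $\mathcal F_n^{W^\Lambda}$. Together with (6), this proves Theorem 6.1. ∎

### 6.3. Proofs of Theorems B and C

The first assertion of Theorem B follows from Theorem 6.1 and (F3). The case $N^\sharp\cong N$ of Theorem A requires an even row containing both $0$ and $\frac12$. If this never occurs, induction and translation show that $\Sigma$ fixes every simple module.

In the class of a finite-dimensional module, every form $\lambda^k_i\pm\lambda^{k+1}_j$ is an edge and $W^\Lambda=\prod_{k<n}W_k$. Let $\tilde W$ be the group of all signed permutations of the rows $k<n$. Then $\mathcal F_n^{W^\Lambda}$ is the sum of the $\eta$-eigenspaces of $\tilde W$, where $\eta$ is trivial on permutations and has value $\eta_k$ on a sign change in row $k$.

A $\tilde W$-orbit of path systems is specified by the lowest row of the path through each top coordinate, together with a multiset of intervals $[i,j]$, $j<n$, recording the other paths. Choose a representative whose edges are all differences. Its stabilizer is generated by permutations of equal paths and negations of whole paths, in both cases among paths not reaching row $n$.

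The permutations fix the sign function. Negating a path $[i,j]$ multiplies it by $(-1)^{j-i}$. So the orbit contributes one dimension to the $\eta$-eigenspace exactly when $\eta_i\cdots\eta_j=(-1)^{j-i}$ for all its intervals. This is (1), and Theorem B is proved.

For Theorem C, only the two inequalities remain. Freeness gives $U/U\mathfrak m_\lambda\ne0$, and any simple quotient has weight $\lambda$.

For the upper bound, take $\pi=\emptyset$ in §6.2. Then $\mathcal S_y$ is the only possible composition factor of $\mathbf P[t^{-1}]$. So for every $\lambda\in\Lambda$ with $\lambda^n=y$, the class of $U/U\mathfrak m_\lambda$ is a multiple of $\Phi_\emptyset(y)$. Every simple module of class $\Lambda$ with infinitesimal character $y$ therefore occurs in $\Phi_\emptyset(y)$. This is the class of an actual module whose $\lambda$-weight space has dimension $|W^\Lambda\lambda|\le\prod_{k<n}|W_k|$. ∎

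### 6.4. Carrying out the recursion

To apply Theorem A, one must know which simple modules are full, and which survive translation to a wall. Both questions ask which basis elements survive in a space of coinvariants. This can be decided inside $\mathcal F_n$.

Keep $y$ as in §6.1. For each orbit of matchings choose a dominant admissible point $x_\gamma$, and order the orbits so that $(x_\gamma,x_\gamma)$ weakly increases. Label a basis element of $\mathcal C_n$ with lowest type $N$ at $x_\gamma$ by the pair $(\gamma,\text{label of }N)$. If there are two such $N$, take the larger label. In lexicographic order, the spans $\mathcal C_n^{\ge\ell}$ of the basis elements with label $\ge\ell$ form a complete flag.

Taking the $x_\gamma$-eigenspace of $\Phi(y)$ defines a map $\rho_\gamma$ from $\mathcal C_n$ to the $\operatorname{Stab}\gamma$-coinvariants of $\mathcal C_{n-1}$. Up to a positive factor, it substitutes $(x_\gamma,y)$ into the factor $\mathcal E$ of $\mathcal F_n$. Indeed, this holds by construction for the spanning families $\Phi_\pi$.

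The map $\rho_\gamma$ kills basis elements with later matchings. By Lemma 5.2, it sends one with lowest type $N$ at $x_\gamma$ to a positive multiple of the class of $N$. Hence
$$\mathcal C_n^{\ge(\gamma,\ell)}=\{\Phi:\ \rho_{\gamma'}\Phi=0\text{ for }\gamma'<\gamma,\quad\rho_\gamma\Phi\in\operatorname{im}\mathcal C_{n-1}^{\ge\ell}\}.$$
This computes the flag inductively. The labels that survive in the coinvariants are the jumps of its image there.

## 7. The Galois order conjecture

Let $\mathbb L$ be the field of rational functions in $\lambda$, let $\mathcal M$ be the group of integer shifts of the rows below $n$, and put $W=\prod_{k\le n}W_k$. Disch constructed an embedding $\varphi:U\to\mathbb L\#\mathcal M$ extending $\Gamma\subset\mathbb L$. A Galois order structure in this skew group algebra requires such an embedding with $W$-invariant image.

**Proposition 7.1.** *For $n\ge4$ there is no embedding $\psi:U\to(\mathbb L\#\mathcal M)^W$ extending $\Gamma\subset\mathbb L$.*

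*Proof.* Suppose $\psi$ exists. We first show that for each $u\in U$, the coefficients $\psi(u)_0$ and $\varphi(u)_0$ of the trivial shift agree. Choose $\sum a_i\otimes b_i\in\Gamma\otimes\Gamma$ vanishing on the graphs of the finitely many nonzero shifts that occur, with restriction $d\ne0$ to the diagonal. Then $u'=\sum a_iub_i$ has images $d\,\psi(u)_0$ and $d\,\varphi(u)_0$. The first is $W$-invariant, so it equals $c/c'$ with $c,c'\in\Gamma$. Injectivity gives $c'u'=c$, so the two images agree.

Let $I=E_{34}-E_{43}$ and $x=\lambda^3_1$. The operator $\varphi(I)$ only shifts $x$, by $0$ or $\pm1$. The same holds for $\psi(I)$, since both have the same annihilator in $\Gamma\otimes\Gamma$. Let $f(x)$ be the coefficient of the step $x\to x+1$ in $\psi(I)$, suppressing the other variables. By $W_3$-invariance, the coefficient of $x\to x-1$ is $f(-x)$.

Apply the first paragraph to $IhI$ for all $h\in Z(\mathfrak g_3)$. With $l=x+\frac12$, the Gelfand–Tsetlin formulas give
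$$f(l-\tfrac12)\,f(-l-\tfrac12)=\pm\frac{\big(l^2-(\lambda^2_1)^2\big)\big(l^2-(\lambda^4_1)^2\big)\big(l^2-(\lambda^4_2)^2\big)}{l^2(4l^2-1)}.$$
Since $f$ is invariant under $-1\in W_4$, the two factors on the left have the same order along $l=\lambda^4_1$. The right side has order one there, a contradiction. ∎
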